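\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{subsection}

\newcommand\z{\mathbb{Z}}
\newcommand\q{\mathbb{Q}}
\newcommand\ft{\mathbb{F}_2}
\newcommand\sph{\mathbb{S}}
\newcommand\lam{\Lambda}
\newcommand\ct{\mathcal{T}}
\newcommand\cc{\mathcal{C}}
\newcommand\cd{\mathcal{D}}
\newcommand\nn{\mathfrak{n}}
\newcommand\kmw{K^{MW}}
\DeclareMathOperator\chow{Chow}
\DeclareMathOperator\pic{Pic}
\DeclareMathOperator\spe{Spec}
\DeclareMathOperator\sper{Sper}
\DeclareMathOperator\homm{Hom}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\cdim{cd}
\newcommand\pt{\mathrm{pt}}
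\newcommand\mgl{\mathrm{MGL}}

\begin{document}

\title{On the $K$-theory of compact motivic spectra and of their motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare the algebraic $K$-theory of the category $SH^c(k)$ of compact motivic spectra over a perfect field $k$ with that of the category $DM^c(k)$ of geometric motives. For non-orderable $k$ we prove that motivization is bijective on $K_i$ for $i\le 0$ and surjective on $K_1$. For $i\geq 1$ it is bijective on $K_i$ after inverting $(i+1)!$ and the exponential characteristic. In particular, the Grothendieck ring of compact motivic spectra is the Grothendieck ring of Chow motives (in positive characteristic one inverts the characteristic in the coefficients for this last identification). For formally real $k$ the map on $K_0$ is surjective, and its kernel is generated by classes coming from line bundles over the Grothendieck--Witt ring. This kernel vanishes for real closed fields and number fields.

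As an application, we extend the quadratic Euler characteristic to all Chow motives, and prove that for a smooth projective variety it depends only on the Chow motive modulo $2$.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $k$ be a perfect field. The motivization functor $M:SH(k)\to DM(k)$ replaces a motivic spectrum by a much more accessible object, and one would like to know what is lost on the way. Bachmann \cite{bachcons} proved that $M$ is conservative on compact objects and injective on Picard groups if $k$ has finite cohomological $2$-dimension. Bondarko \cite{binf} showed that conservativity on compact objects holds precisely when $k$ is non-orderable. These results concern objects whose motive is zero or invertible. In general, non-isomorphic compact spectra may have isomorphic motives, and it is not clear which motives come from spectra.

In this paper we study these two problems on the level of additive invariants, that is, of algebraic $K$-theory. For motives the situation is well understood. If the exponential characteristic $e$ of $k$ is inverted in the coefficients, then $DM^c(k)$ carries the Chow weight structure, and so its Grothendieck ring is that of Chow motives \cite{bws,bzp}. For $SH^c(k)$ this method is not available: as noted in Remark 3.1.2(2) of \cite{binf}, the Hopf map $\eta$ rules out a Chow weight structure. The $K$-theory of motivic spaces and spectra was studied by R\"ondigs \cite{ron}, who constructed a motivic measure with values in it that refines the one of Gillet and Soul\'e \cite{gs}. We are not aware of an earlier description of $K_0(SH^c(k))$ for any field.

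Our central result is Theorem \ref{tmain}. It says that for any non-orderable $k$ the map
$$K_i(SH^c(k))\to K_i(DM^c(k))$$
is bijective for $i\le 0$ and surjective for $i=1$. No prime has to be inverted here, and neither resolution of singularities nor alterations are used. If $k$ is formally real then the map is bijective for $i<0$ and surjective for $i=0$. Its kernel on $K_0$ is the ideal generated by explicit $2$-primary torsion classes indexed by $\pic(GW(k))$, and it vanishes if $\cdim_2k(\sqrt{-1})\le 2$. Thus there is a ring isomorphism
$$K_0(SH^c(k))\cong K_0(\chow(k))$$
for every non-orderable field of characteristic $0$, every number field, and every real closed field. Over these fields any additive invariant of compact motivic spectra depends only on the motive, and extends uniquely to all geometric motives.

We also treat the higher groups. For non-orderable $k$ the map on $K_i$ becomes bijective after inverting $e\cdot (i+1)!$; see Theorem \ref{thigh}. Together, these statements are a motivic counterpart of Waldhausen's comparison \cite{wald} of the $K$-theory of the sphere spectrum with that of $\z$.

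The quadratic Euler characteristic $\chi(X)\in GW(k)$ of \cite{levenum} is an additive invariant of spectra that is not visibly one of motives. Indeed, $M$ sends it to an integer, and the formula of Levine and Raksit \cite{lr} expresses it through an intersection form, which an isomorphism of motives need not respect. We prove that in characteristic $\neq 2$ it is nevertheless determined by the Chow motive of $X$ with $\ft$-coefficients. Moreover, every Chow motive has a quadratic Euler characteristic (Theorem \ref{teuler}).

Let us say a few words about the proof. The invariance of low $K$-groups under nilpotent extensions is known for connective ring spectra and for categories with weight structures \cite{bgt,sos,es}. It does not apply directly, since in $SH(k)$ there are non-zero morphisms $X\to Y[i]$ with $i>0$ between smooth projective varieties. We filter $SH^c(k)$ by dimension and effectivity simultaneously, and prove that these morphisms disappear in the successive quotients. Thus each quotient has a weight structure, although $SH^c(k)$ has no Chow one. We then show that $M$ is a nilpotent extension on each quotient, except for those generated by zero-dimensional varieties over a formally real field. The latter are handled by means of signatures. The interaction of the two filtrations was studied by Bondarko in \cite{binters}, and the idea that generic points behave as projective objects underlies his Gersten weight structures \cite{bger}. Our nilpotence argument rests on a generation statement for homotopy modules that goes back to Levine \cite{levgw} and Bachmann \cite{bachcons}. The reduction to fields of finite transcendence degree is the continuity argument of \cite{binf}.

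The paper is organized as follows; each section starts with a more detailed summary.

In \S\ref{sprelim} we collect the facts we need on $K$-theory, motivic categories, and quadratic forms.

In \S\ref{smain} we study the filtration and prove the main comparison theorem.

In \S\ref{ssuppl} we treat higher $K$-groups, Euler characteristics, and base schemes.

\section{Preliminaries}\label{sprelim}

In \S\ref{snot} we fix notation. In \S\ref{skt} we list some properties of the $K$-theory of connective ring spectra. In \S\ref{smot} we introduce our motivic categories, with rather general coefficients. In \S\ref{switt} we discuss Grothendieck--Witt rings and generators of homotopy modules.

\subsection{Some notation and terminology}\label{snot}

\begin{itemize}
\item $k$ is a perfect field of exponential characteristic $e$. A \emph{function field} is a finitely generated extension of $k$. Varieties over $k$ need not be connected, and $\pt=\spe k$.

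\item A field is \emph{non-orderable} if $-1$ is a sum of squares in it, and \emph{formally real} otherwise. The profinite space of orderings of a field $F$ is $\sper F$. We write $C(T,A)$ for the group of locally constant functions from $T$ to $A$.

\item We call $k$ \emph{small} if it has finite transcendence degree over its prime field. Any $k$ is the filtered union of its small perfect subfields. If $k$ is non-orderable then so are all sufficiently large ones among them.

\item Our triangulated categories are stable $\infty$-categories. We write $\cc(A,B)$ for the group of morphisms in the homotopy category, and $\cc^c$ for the subcategory of compact objects. The symbol $\cc/\cd$ denotes the idempotent completion of the Verdier quotient.

\item We use the homological convention for $t$-structures. An object is \emph{$m$-connective} if it lies in $\cc_{\ge m}$; connective means $0$-connective.

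\item $K$ is non-connective algebraic $K$-theory. For an exact functor (or a morphism of ring spectra) $\phi$ we write $\Phi(\phi)$ for the fibre of the induced map of $K$-theory spectra. So $\Phi(\phi)$ is $m$-connective if and only if $K_i(\phi)$ is bijective for $i<m$ and surjective for $i=m$.
\end{itemize}

\subsection{On the $K$-theory of connective ring spectra}\label{skt}

The functor $K$ commutes with filtered colimits and turns $\cd\to\cc\to\cc/\cd$ into a fibre sequence \cite{bgt}. An idempotent complete $\cc$ that is generated as a thick subcategory by one object is the category of perfect modules over the endomorphism ring spectrum of this object.

For a non-unital ring $J$ and $i\le0$ we put $K_i(J)=\ker(K_i(\z\ltimes J)\to K_i(\z))$. These groups commute with filtered colimits and vanish if $J$ is nilpotent. An ideal $J'\subset J$ gives an exact sequence
\begin{equation}\label{ebass}
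K_0(J')\to K_0(J)\to K_0(J/J')\to K_{-1}(J')\to K_{-1}(J)\to\cdots;
\end{equation}
see \cite[Chapters II, III]{kbook}.

A morphism $\phi$ of connective ring spectra is a \emph{nilpotent extension} if $\pi_0\phi$ is surjective with nilpotent kernel.

\begin{pr}\label{pk}
Let $\phi:A\to A'$ be a morphism of connective associative ring spectra.
\begin{enumerate}
\item\label{ikw} If the fibre of $\phi$ is $m$-connective with $m\ge1$, then $\Phi(\phi)$ is $(m+1)$-connective.
\item\label{ikj} If $\pi_0\phi$ is surjective with kernel $J$, then $\pi_i\Phi(\phi)\cong K_i(J)$ for $i\le 0$. In particular, $\Phi(\phi)$ is $1$-connective if $\phi$ is a nilpotent extension.
\item\label{ikl} Suppose that $\phi$ is a nilpotent extension and a rational equivalence. Then the homotopy groups of $\Phi(\phi)$ are torsion, and $\Phi(\phi)_{(\ell)}\simeq\Phi(\phi_{(\ell)})_{(\ell)}$ for every prime $\ell$.
\end{enumerate}
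\end{pr}
\begin{proof}
\ref{ikw}. This is due to Waldhausen \cite{wald}, and to \cite[Theorem 9.53]{bgt} in negative degrees; see also \cite[Lemma 2.4]{lt}.

\ref{ikj}. By assertion \ref{ikw} we have $K_i(A)\cong K_i(\pi_0A)$ for $i\le1$, and similarly for $A'$. It remains to apply the five lemma and classical excision in degrees $\le0$.

\ref{ikl}. By the theorems of Goodwillie and of Dundas--Goodwillie--McCarthy (see \cite[\S3]{lt}), the relative $K$-theory of a nilpotent extension is rationally the relative negative cyclic homology of the rationalizations, and modulo $\ell$ it is relative $TC/\ell$. Hence both $\Phi(\phi)$ and $\Phi(\phi_{(\ell)})$ are rationally trivial. The map between them is an equivalence modulo $\ell$, since $THH(A)/\ell\simeq THH(A_{(\ell)})/\ell$ and similarly for $A'$.
\end{proof}

\subsection{On motivic categories}\label{smot}

We fix a connective commutative ring spectrum $R$ and a nilpotent ideal $\nn\subset\pi_0R$, and put $\lam=\pi_0R/\nn$. We write $SH_R$ for the category of $R$-modules in $SH(k)$, and $DM_\lam$ for Voevodsky's (big, non-effective) category of motives with $\lam$-coefficients. The main case is $(R,\lam)=(\sph,\z)$, where $\sph$ is the sphere spectrum; then we write $SH$ and $DM$. If $\lam\subset\q$ and $R$ is the corresponding localization of $\sph$, we get the categories denoted by $SH_\lam(k)$ and $DM_\lam(k)$ in \cite{binf}. In \S\ref{seuler} we will also need $(R,\lam)=(\z/2^m,\ft)$.

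Let $\ct$ be either $SH_R$ or $DM_\lam$. The object of $\ct$ associated with a smooth variety $X$ is also denoted by $X$, and $-\{n\}$ is the tensor product with $\mathbb{G}_m^{\wedge n}$. The objects $X\{n\}$, $n\in \z$, compactly generate $\ct$. The functor $M:SH_R\to DM_\lam$ is symmetric monoidal, respects colimits, and sends $X\{n\}$ to $X\{n\}$. Its right adjoint $U$ respects colimits. The restriction of $M$ to compact objects is denoted by $M^c$.

For $E\in\ct$ and a function field $F=k(X)$ we put
$$\pi_i(E)_n(F)=\varinjlim_V\ct(V[i],E\{n\}),$$
where $V$ runs through the dense open subsets of $X$. If $X$ is not connected, we write $\pi_i(E)_n(k(X))$ for the same colimit; it is the sum over the components of $X$.

\begin{pr}\label{pmot}
\begin{enumerate}
\item\label{imt} $\ct$ has a homotopy $t$-structure, for which $E$ is connective if and only if $\pi_i(E)_n(F)=0$ for all $i<0$, $n$, and $F$. The objects $X\{n\}$ are connective. The functors $N\mapsto N_n(F):=\pi_0(N)_n(F)$ on the heart are exact and jointly conservative, and they take the value $\pi_i(E)_n(F)$ on the $i$th homotopy object $\pi_i(E)$.

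\item\label{imh} $M$ preserves connective objects and $U$ is $t$-exact. The functor $U$ identifies the heart of $DM_\lam$ with the full subcategory of the heart of $SH_R$ on which $\eta$ and $\nn$ act by zero. Hence $\pi_0(ME)=\pi_0(E)/(\eta,\nn)$ for connective $E$.

\item\label{imp} If $V$ is a dense open subset of a smooth variety $X$, then the cone of $V\to X$ is a finite extension of objects $Z\{c\}[c]$ with $Z$ smooth, $c\ge1$, and $c+\dim Z\le\dim X$. In particular, it is $1$-connective.

\item\label{imc} If $k$ is a filtered union of perfect subfields $k_\alpha$, then $\ct^c(k)\simeq\varinjlim\ct^c(k_\alpha)$.

\item\label{imd} If $e$ is invertible in $\lam$, then all objects of $\ct^c$ are dualizable and $K_0(DM^c_\lam)\cong K_0(\chow(k,\lam))$.

\item\label{imr} Let $k$ be formally real and $\rho=[-1]:\pt\to\pt\{1\}$. Then $SH[\rho^{-1}]$ is equivalent, as a tensor category, to the category of sheaves of spectra on $\sper k$. A zero-dimensional smooth $Z$ corresponds to the suspension spectrum of the finite covering $\sper Z\to\sper k$; in particular, the objects $Z[\rho^{-1}]$ generate this category. The induced map $GW(k)\to C(\sper k,\z)$ is the signature.
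\end{enumerate}
\end{pr}
\begin{proof}
For $(R,\lam)=(\sph,\z)$, assertions \ref{imt} and \ref{imh} are theorems of Morel \cite{mor}, Voevodsky, and D\'eglise \cite[Theorem 1.3.4]{deg}; see \cite[\S3]{bachcons} for this formulation. The general case follows by passing to modules, because $R$ is connective.

\ref{imp}. Since $k$ is perfect, there is a chain of open subsets $V=V_0\subset\dots\subset V_r=X$ such that each $V_i\setminus V_{i-1}$ is smooth and connected, with trivial normal bundle in $V_i$. Now apply homotopy purity.

\ref{imc}. See \cite[\S4.3]{cd} and \cite[Example 2.6]{cdint}.

\ref{imd}. See \cite[Appendix B]{lyz} for duality. The second statement comes from the Chow weight structure \cite{bws,bzp,boi}.

\ref{imr}. This is \cite[Theorem 35]{bachret}.
\end{proof}

\subsection{On Grothendieck--Witt rings and homotopy modules}\label{switt}

For a field $F$ let $I(F)\subset GW(F)$ be the ideal of elements of rank $0$. It maps isomorphically onto the fundamental ideal of the Witt ring. By Morel's theorem \cite{mor}, $GW(k)$ is the endomorphism ring of $\pt\in SH$. We put
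$$\theta=\langle-1\rangle-1=\eta\rho=\rho\eta.$$

\begin{pr}\label{pwitt}
Let $F$ be a field and $I=I(F)$.
\begin{enumerate}
\item\label{iw1} $\theta$ acts on $I$ as $-2$, and $\bigcap_nI^n=0$. If $F$ is non-orderable then $I$ is killed by a power of $2$.
\item\label{iw2} Let $c\ge 1$. Then $I^{n+1}=2I^n$ for all $n\ge c$ in each of the following cases: (a) $\operatorname{char}F\ne2$ and $\cdim_2F(\sqrt{-1})\le c$; (b) the transcendence degree of $F$ over its prime field is at most $c-2$.
\item\label{iw3} The kernel of $\sgn:I\to C(\sper F,2\z)$ is the subgroup of $2$-primary torsion. If $I^{n+1}=2I^n$ for all $n\ge c$, then the image contains $C(\sper F,2^c\z)$.
\item\label{iw4} The map $P\mapsto[P]-1$ gives an isomorphism $\pic(GW(F))\cong K_0(I)$.
\end{enumerate}
\end{pr}
\begin{proof}
We use \cite{ekm} as a general reference. Assertion \ref{iw1} is standard; the second part is the Arason--Pfister theorem.

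\ref{iw2}. In case (a) we have $I^{n+1}(F(\sqrt{-1}))=0$, by the Milnor conjecture \cite{ovv} and assertion \ref{iw1}. A Pfister form that becomes hyperbolic over $F(\sqrt{-1})$ is either hyperbolic or the product of $\langle1,1\rangle$ and a Pfister form. This gives the claim. In characteristic $\neq 2$, case (b) is contained in case (a). In characteristic $2$ we have $[F:F^2]\le2^{c-2}$, so that $I^{c-1}=0$.

\ref{iw3}. The first part is Pfister's local--global principle. For any $f\in C(\sper F,\z)$ we have $2^nf\in\sgn(I^n)$ for large $n$ (see \cite[\S33]{ekm}), and $I^n=2^{n-c}I^c$.

\ref{iw4}. By assertion \ref{iw1} the ring $GW(F)$ has no non-trivial idempotents. It is a filtered union of subrings that are finite over $\z$. Hence $K_0(GW(F))=\z\oplus\pic(GW(F))$. Lastly, $GW(F)=\z\ltimes I$.
\end{proof}

By Feld's theorem \cite[Theorem 1]{feld}, the heart of $SH$ is equivalent to the category of Milnor--Witt cycle modules. Such a module is a family of graded $\kmw_*(F)$-modules $N_*(F)$, indexed by function fields, with restrictions, transfers, and residues. In particular, a family of graded submodules that is stable under these three operations defines a subobject in the heart. Transfers and residues involve twists by one-dimensional vector spaces, which we trivialize. Another trivialization changes these maps by a factor $\langle u\rangle$, and this has no effect below.

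The next statement is a variant of results of Levine \cite{levgw} and Bachmann \cite[Theorem 15]{bachcons}. We include a proof, since we need it for imperfect function fields of any characteristic.

\begin{pr}\label{pgen}
Let $X$ be a smooth variety and let $N=\pi_0(X)$ in the heart of $SH_R$. Then for every function field $F$ and every $n\ge1$
$$N_n(F)=\sum_{F'/F\text{ finite}}\tr_{F'/F}\bigl(\kmw_n(F')\cdot N_0(F')\bigr).$$
\end{pr}
\begin{proof}
Let $N'_n(F)$ be the right hand side for $n\ge1$, and put $N'_n(F)=N_n(F)$ for $n\le0$. This family is stable under transfers by transitivity. By the projection formula it is stable under multiplication by $\eta$ and by symbols. It is stable under restrictions by the base change formula, which writes the restriction of a transfer as a sum of transfers of $GW$-multiples of restrictions.\footnote{This includes inseparable extensions. Transfers are the Gysin maps of \cite{djk}, and these commute with flat base change. The base change $Z$ of $\spe F'$ may be non-reduced. However, by nil-invariance and purity its fundamental class lies in a free $GW(Z_{red})$-module generated by the fundamental class of $Z_{red}$.}

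The residue of a transfer is a sum of transfers of residues. So it remains to prove that $\partial_w(\kmw_n(F')N_0(F'))\subset N'_{n-1}(\kappa(w))$ for $n\ge 1$ and a geometric discrete valuation $w$ of $F'$. The ring $\kmw_*(F')$ is generated by $\eta$, the symbols of $w$-units, and the symbol of a uniformizer $\varpi$; moreover, $[\varpi]^2=[-1][\varpi]$. Hence $\kmw_n(F')N_0(F')$ is contained in the span of the elements $[u_1]\cdots[u_{n-1}]z$, where the $u_i$ are $w$-units and $z\in N_1(F')$. The residue of such an element is a $GW$-multiple of $[\bar u_1]\cdots[\bar u_{n-1}]\partial_w z$, and $\partial_wz\in N_0(\kappa(w))$. This proves the inclusion.

Thus $N'$ is a subobject of $N$ in the heart of $SH$, and $(N/N')_0=0$. So there are no non-zero morphisms from $X\in SH$ to $N/N'$. Since $N$ is a quotient of a sum of copies of the homotopy module of $X\in SH$, we obtain $N/N'=0$.
\end{proof}

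\section{Main comparison results}\label{smain}

In \S\ref{sfilt} we define a filtration of $\ct^c$ and prove that its quotients are generated by objects with connective endomorphism ring spectra. In \S\ref{snil} we show that $M$ induces nilpotent extensions of these ring spectra, with one family of exceptions. The exceptions are analyzed in \S\ref{sreal}. In \S\ref{sthm} we assemble the pieces.

\subsection{The filtration by dimension and effectivity}\label{sfilt}

\begin{defi}\label{dfilt}
1. For $a,b\in\z$ let $\ct^{[a,b]}\subset\ct^c$ be the thick subcategory generated by the objects $X\{j\}$ with $j\ge a$ and $j+\dim X\le b$. It is zero if $a>b$.

2. For $d\ge0$ we put $Q_d(\ct)=\ct^{[0,d]}/\ct^{[1,d]}$.

3. We write $L=L_d:\ct\to\ct$ for the Bousfield localization whose kernel is the localizing subcategory generated by $\ct^{[1,d]}$. An object is \emph{local} if it is right orthogonal to $\ct^{[1,d]}$.

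4. A \emph{test pair} $(F,j)$ consists of a function field $F$ and an integer $j\ge1$ with $j+\operatorname{trdeg}_kF\le d$.
\end{defi}

The category $\ct^c$ is the filtered union of the $\ct^{[a,b]}$. Each of these has the finite filtration
\begin{equation}\label{efilt}
\ct^{[a,b]}\supset\ct^{[a+1,b]}\supset\dots\supset\ct^{[b,b]}\supset0,
\end{equation}
and the twist $-\{-j\}$ identifies $\ct^{[j,b]}/\ct^{[j+1,b]}$ with $Q_{b-j}(\ct)$. The category $Q_d(\ct)$ is generated by the smooth varieties of dimension at most $d$. By Neeman's localization theorem \cite{nee}, $L$ respects coproducts, and the spectrum of maps from $A$ to $B$ in $Q_d(\ct)$ is the spectrum of maps from $A$ to $LB$ in $\ct$, for $A,B\in\ct^{[0,d]}$. All these constructions are compatible with $M$, in the sense that $M$ sends $SH_R^{[a,b]}$ into $DM_\lam^{[a,b]}$.

\begin{pr}\label{pconn}
Fix $d\ge0$, and let $E\in\ct$.
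\begin{enumerate}
\item\label{ic1} $E$ is local if and only if $\pi_i(E)_{-j}(F)=0$ for all $i\in\z$ and all test pairs $(F,j)$.
\item\label{ic2} Let $m\in\z$, and suppose that $\pi_i(E)_{-j}(F)=0$ for all $i<m$ and all test pairs. Then the fibre of $E\to LE$ is $m$-connective. In particular, if $E$ is connective then so is $LE$, and $\pi_0(E)\to\pi_0(LE)$ is an epimorphism.
\item\label{ic3} Let $X$ and $Y$ be smooth of dimension at most $d$. Then
$$Q_d(\ct)(X[i],Y)=\pi_i(LY)_0(k(X)).$$
This group vanishes for $i<0$. For $i=0$ each of its elements is represented by a $\ct$-morphism $V\to Y$, where $V\subset X$ is open and dense.
\end{enumerate}
\end{pr}
\begin{proof}
\ref{ic1}. The condition is clearly necessary. Conversely, assume it holds. We prove by induction on $\dim Z$ that $\ct(Z\{j\}[i],E)=0$ for all $i$, whenever $j\ge1$ and $j+\dim Z\le d$. By assumption, any morphism $Z\{j\}[i]\to E$ vanishes on $V\{j\}[i]$ for some dense open $V\subset Z$. So it factors through the cone of $V\{j\}[i]\to Z\{j\}[i]$. By Proposition \ref{pmot}(\ref{imp}) this cone is an extension of shifts of objects $Z'\{j+c\}$ with $\dim Z'<\dim Z$ and $j+c+\dim Z'\le d$. The inductive hypothesis applies to them.

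\ref{ic2}. Consider the $t$-structure on $\ct$ generated by the compact objects $Z\{j\}[m]$ with $j\ge1$ and $j+\dim Z\le d$ (see \cite[Theorem A.1]{ajs}). It gives a triangle
$$E'\to E\to E''$$
in which $E'$ is built from these objects by extensions, suspensions, and coproducts, and $\ct(Z\{j\}[i],E'')=0$ for all such $Z,j$ and all $i\ge m$. Thus $LE'=0$, and $E'$ is $m$-connective for the homotopy $t$-structure.

Let $(F,j)$ be a test pair. The group $\pi_i(E'')_{-j}(F)$ vanishes for $i\ge m$ by construction. For $i<m$ it vanishes because it sits between the groups $\pi_i(E)_{-j}(F)=0$ and $\pi_{i-1}(E')_{-j}(F)=0$ in an exact sequence. By assertion \ref{ic1} the object $E''$ is local. Hence $E''=LE$.

\ref{ic3}. For a dense open $V\subset X$ the cone of $V\to X$ lies in $\ct^{[1,d]}$, by Proposition \ref{pmot}(\ref{imp}). So $\ct(X[i],LY)\to\ct(V[i],LY)$ is bijective, and we pass to the colimit over $V$. The remaining statements follow from assertion \ref{ic2}.
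\end{proof}

\begin{rema}
By \cite[Theorem 4.3.2]{bws}, assertion \ref{ic3} means that $Q_d(\ct)$ has a bounded weight structure whose heart consists of the retracts of smooth varieties of dimension at most $d$. We will only use the resulting connectivity of endomorphism ring spectra.
\end{rema}

\subsection{Motivization as a nilpotent extension}\label{snil}

Fix $d\ge0$. For a smooth $X$ of dimension at most $d$, let $A_X$ and $A'_X$ be the endomorphism ring spectra of $X$ in $Q_d(SH_R)$ and $Q_d(DM_\lam)$, respectively. They are connective by Proposition \ref{pconn}(\ref{ic3}). The functor $M$ induces a morphism $\phi_X:A_X\to A'_X$. The element $\theta$ and the ring $\pi_0R$ act on $\pi_0A_X$ through its centre.

\begin{theo}\label{tnil}
\begin{enumerate}
\item\label{in1} $\pi_0\phi_X$ is surjective. Modulo $\nn\cdot\pi_0A_X$, every element of its kernel $J_X$ is represented by a composition $V\to X\{1\}\stackrel{\eta}{\to}X$, where $V\subset X$ is open and dense.
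\item\label{in2} If $k$ is small then $J_X^n\subset\theta\cdot\pi_0A_X+\nn\cdot\pi_0A_X$ for some $n$.
\item\label{in3} The image of $\theta$ in $\pi_0A_X$ is nilpotent in each of the following cases: (a) $k$ is non-orderable; (b) $2$ is nilpotent in $\lam$; (c) $d\ge1$.
\end{enumerate}
Consequently, $\phi_X$ is a nilpotent extension if $k$ is small and one of (a), (b), (c) holds.
\end{theo}
\begin{proof}
\ref{in1}. Write $L'$ for the localization functor on $DM_\lam$. Put $N=\pi_0(LX)$ and $N'=\pi_0(L'MX)$. By Proposition \ref{pmot}(\ref{imh}) we may view $\bar N=N/(\eta,\nn)$ as an object of the heart of $DM_\lam$.

By Proposition \ref{pconn}(\ref{ic1}), an object $G$ of either heart is local if and only if $G_{-j}(F)=0$ for all test pairs. This condition holds for $N$ and $N'$. It passes to quotients, so it holds for $\bar N$. For any local $G$ in the heart of $DM_\lam$ the object $UG$ is local as well. Since $LX$ and $L'MX$ are connective, we get
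$$\homm(N',G)=DM_\lam(MX,G)=SH_R(X,UG)=\homm(N,UG)=\homm(\bar N,G).$$
Hence $N'\cong\bar N$, compatibly with the epimorphisms from $\pi_0(X)$ onto both sides.

By Proposition \ref{pconn}(\ref{ic3}), the map $\pi_0\phi_X$ is therefore the projection
$$N_0(k(X))\to N_0(k(X))/\bigl(\eta N_1(k(X))+\nn N_0(k(X))\bigr).$$
It remains to note that $\pi_0(X)_1(k(X))\to N_1(k(X))$ is surjective.

\ref{in2}. Say that $f\in\pi_0A_X$ has \emph{order $n$} if it is represented by a composition $V\to X\{n\}\stackrel{\eta^n}{\to}X$ for some dense open $V$. We claim that if $f$ has order $n$ and $g$ has order $1$, then $gf$ has order $n+1$.

Let $f$ and $g$ be given by $f':V\to X\{n\}$ and $g':V'\to X\{1\}$. The cone of $V'\{n\}\to X\{n\}$ is $1$-connective. So, after shrinking $V$, the morphism $f'$ lifts to $f'':V\to V'\{n\}$. Then $gf$ is represented by $\eta\circ g'\circ\eta^n\circ f''$. By the naturality of $\eta$ this equals $\eta^{n+1}\circ g'\{n\}\circ f''$, which proves the claim.

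Together with assertion \ref{in1}, the claim shows that $J_X^n$ lies, modulo $\nn\cdot\pi_0A_X$, in the image of $\eta^n\pi_0(X)_n(k(X))$. Let $F$ be the function field of a component of $X$. Since $\eta^n\kmw_n(F')=I^n(F')$, Proposition \ref{pgen} gives
$$\eta^n\pi_0(X)_n(F)=\sum_{F'/F}\tr_{F'/F}\bigl(I^n(F')\cdot\pi_0(X)_0(F')\bigr).$$
Let $t$ be the transcendence degree of $k$ over its prime field, and take $n=t+d+3$. By Proposition \ref{pwitt}(\ref{iw1},\ref{iw2}) we have $I^n(F')=\theta I^{n-1}(F')$ for all these $F'$. Transfers commute with $\theta$, so the sum lies in $\theta\cdot\pi_0(X)_0(F)$.

\ref{in3}. We have $\theta^{m+1}=(-2)^m\theta$. This settles case (b), and also case (a) by Proposition \ref{pwitt}(\ref{iw1}).

In case (c) we may assume that $k$ is formally real. Since $\theta=\eta\rho=\rho\eta$, inverting $\theta$ also inverts $\rho$. By Proposition \ref{pmot}(\ref{imr}), the telescope $X[\theta^{-1}]$ lies in the localizing subcategory generated by the objects $Z[\theta^{-1}]$ with $\dim Z=0$; this holds in $SH$, hence in $SH_R$. Now $\rho$ gives $Z[\theta^{-1}]\simeq Z\{1\}[\theta^{-1}]$, and $Z\{1\}$ belongs to $SH_R^{[1,d]}$ because $d\ge1$. So $L(X[\theta^{-1}])=0$. As $L$ respects coproducts and $X$ is compact, we obtain $(\pi_0A_X)[\theta^{-1}]=0$.
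\end{proof}

\subsection{Zero-dimensional varieties over formally real fields}\label{sreal}

In this subsection $k$ is formally real, $(R,\lam)=(\sph,\z)$, and $d=0$. So $L$ is the identity, and $\pi_0\phi_{\pt}$ is the rank map $GW(k)\to\z$. By Propositions \ref{pk}(\ref{ikj}) and \ref{pwitt}(\ref{iw4}) we have $\pi_0\Phi(\phi_{\pt})=K_0(I(k))=\pic(GW(k))$.

\begin{pr}\label{preal}
1. Let $k$ be small, and let $X$ be a zero-dimensional smooth variety having $\pt$ as a component. Then $\Phi(\phi_X)$ is connective, and the map $\pic(GW(k))\to\pi_0\Phi(\phi_X)$ is surjective.

2. For any formally real $k$ the group $\pic(GW(k))$ is $2$-primary torsion. It is zero if $\cdim_2k(\sqrt{-1})\le2$.
\end{pr}
\begin{proof}
1. Put $J=J_X$. By Proposition \ref{pk}(\ref{ikj}) we have to study $K_i(J)$ for $i\le0$.

The object $X$ is self-dual in $SH$. Hence $\pi_0A_X$ is additively the sum of the groups $GW(F)$ over the residue fields $F$ of $X\times X$, and $J$ is the sum of the $I(F)$. Put $T=\sper k$. Inverting $\rho$ gives a ring homomorphism $s:\pi_0A_X\to B$, where $B$ is the endomorphism ring of the sheaf of free abelian groups on the covering $\sper X\to T$. Additively, $B=C(\sper(X\times X),\z)$ and $s$ is the signature (Proposition \ref{pmot}(\ref{imr})). Put $\bar J=s(J)$. Since $k$ is small, Proposition \ref{pwitt}(\ref{iw2},\ref{iw3}) gives an integer $c$ with
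$$2^cB\subset\bar J\subset2B.$$

The kernel of $J\to\bar J$ is the union of the ideals $J[2^m]$ of elements killed by $2^m$. By Theorem \ref{tnil}(\ref{in2}) we have $J^n\subset\theta\cdot\pi_0A_X$ for some $n$, and $\theta$ acts on $J$ as $-2$. Thus $J[2^m]\cdot J^{nm}=0$, so each $J[2^m]$ is nilpotent. By (\ref{ebass}) we get $K_i(J)\cong K_i(\bar J)$ for $i\le0$. The ring $\bar J/2^cB$ is also nilpotent, so $K_i(2^cB)\to K_i(\bar J)$ is surjective for $i\le0$.

The space $T$ is a finite union of disjoint open subsets over which the covering is trivial of positive degree. So $B$ is a finite product of matrix rings over the corresponding rings of functions. The idempotent $\epsilon\in B$ of the component $\pt$ is full, and $\epsilon B\epsilon=C(T,\z)$. By Morita invariance, applied to $B$ and $B/2^cB$, the inclusion $C(T,2^c\z)\subset2^cB$ induces isomorphisms on $K_i$ for $i\le0$. The ring $C(T,2^c\z)$ is a filtered colimit of finite products of copies of $2^c\z$. The exact sequence for $\z\to\z/2^c$ shows that $K_i(2^c\z)=0$ for $i<0$ and that $K_0(2^c\z)=(\z/2^c)^\times/\{\pm1\}$.

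Therefore $K_i(J)=0$ for $i<0$, and we have a surjection
\begin{equation}\label{esur}
C\bigl(T,(\z/2^c)^\times/\{\pm1\}\bigr)=K_0(C(T,2^c\z))\to K_0(\bar J)\cong K_0(J).
\end{equation}
The inclusion $C(T,2^c\z)\subset\bar J$ factors through $\epsilon\bar J\epsilon=\sgn(I(k))$. Moreover, $K_0(\sgn(I(k)))\cong K_0(I(k))$ by the argument above for $X=\pt$. So (\ref{esur}) factors through $K_0(I(k))=\pic(GW(k))$.

2. For small $k$ the first claim follows from (\ref{esur}) with $X=\pt$, and the general case follows by passing to the colimit. If $\cdim_2k(\sqrt{-1})\le2$, then $I^{n+1}(k)=\theta I^n(k)$ for $n\ge2$. So for $X=\pt$ the proof of (\ref{esur}) works with $c=2$, whether or not $k$ is small. Finally, $(\z/4)^\times=\{\pm1\}$.
\end{proof}

\subsection{The comparison theorem}\label{sthm}

An invertible $GW(k)$-module $P$ is the image of an idempotent matrix over $GW(k)$. This matrix cuts out a retract $S_P\in SH^c$ of a finite sum of copies of $\pt$.

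\begin{theo}\label{tmain}
Let $k$ be a perfect field, and consider $M^c:SH_R^c\to DM_\lam^c$.

I. Assume that $k$ is non-orderable, or that $2$ is nilpotent in $\lam$. Then $K_i(M^c)$ is bijective for $i\le0$ and surjective for $i=1$.

II. Assume that $k$ is formally real and $(R,\lam)=(\sph,\z)$.

1. The spectrum $\Phi(M^c)$ is connective, and $\pi_0\Phi(M^c)$ is a quotient of a direct sum of copies of $\pic(GW(k))$.

2. $K_i(M^c)$ is bijective for $i<0$ and surjective for $i=0$. The kernel of $K_0(M^c)$ is the ideal generated by the classes $[S_P]-1$ for $P\in\pic(GW(k))$, and it is $2$-primary torsion.

3. If $\cdim_2k(\sqrt{-1})\le2$, then the conclusion of assertion I holds.
\end{theo}
\begin{proof}
Write $M^{[a,b]}$ and $Q_d(M)$ for the functors induced by $M$ on the subcategories and quotients of Definition \ref{dfilt}. We make three observations.

Firstly, $\Phi(M^c)$ is the filtered colimit of the spectra $\Phi(M^{[a,b]})$.

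Secondly, by (\ref{efilt}) the spectrum $\Phi(M^{[a,b]})$ has a finite filtration with quotients $\Phi(Q_d(M))$ for $0\le d\le b-a$. Its bottom step is $\Phi(M^{[b,b]})\simeq\Phi(Q_0(M))$.

Thirdly, $Q_d(\ct)$ is the filtered union of the thick subcategories generated by single varieties $X$ of dimension at most $d$ (one takes disjoint unions). On such a subcategory $Q_d(M)$ is the extension of scalars along $\phi_X$. Hence $\Phi(Q_d(M))$ is a filtered colimit of the spectra $\Phi(\phi_X)$.

I. By Proposition \ref{pmot}(\ref{imc}), $\Phi(M^c)$ is the filtered colimit of the corresponding spectra for the small perfect subfields of $k$. So we may assume that $k$ is small, while keeping our hypothesis. Then each $\phi_X$ is a nilpotent extension by Theorem \ref{tnil}, and $\Phi(\phi_X)$ is $1$-connective by Proposition \ref{pk}(\ref{ikj}). The three observations show that $\Phi(M^c)$ is $1$-connective.

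II.1. For $b\in\z$ consider the composition
$$\beta_b:\pic(GW(k))=\pi_0\Phi(\phi_\pt)\to\pi_0\Phi(M^{[0,0]})\stackrel{\{b\}}{\longrightarrow}\pi_0\Phi(M^{[b,b]})\to\pi_0\Phi(M^c).$$
We prove that $\Phi(M^c)$ is connective and that the images of the $\beta_b$ generate $\pi_0\Phi(M^c)$. The maps $\beta_b$ are compatible with extensions of $k$, so we may again assume that $k$ is small.

For $d\ge1$ the spectrum $\Phi(Q_d(M))$ is $1$-connective, by case (c) of Theorem \ref{tnil}. Thus the cofibre of $\Phi(M^{[b,b]})\to\Phi(M^{[a,b]})$ is $1$-connective. By Proposition \ref{preal}(1), the spectrum $\Phi(M^{[b,b]})$ is connective and $\pic(GW(k))$ surjects onto its $\pi_0$. So the same holds for $\Phi(M^{[a,b]})$, and we pass to the colimit.

2, 3. The kernel of $K_0(M^c)$ is the image of $\pi_0\Phi(M^c)$. The image of $\beta_b(P)$ in $K_0(SH^c)$ is $([S_P]-1)\cdot[\pt\{b\}]$. Everything now follows from assertion II.1 and Proposition \ref{preal}(2).
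\end{proof}

\begin{coro}\label{cmain}
Assume that $k$ is non-orderable, or that it is formally real with $\cdim_2k(\sqrt{-1})\le2$. The latter case includes real closed fields, formally real number fields, and formally real function fields of real curves and surfaces.
\begin{enumerate}
\item The functor $M$ induces a ring isomorphism
$$K_0(SH^c_{\sph[1/e]})\cong K_0(\chow(k,\z[1/e])).$$
\item Call an object of $SH$ or $DM$ \emph{finite} if it is obtained from the objects $X\{n\}$ by finitely many shifts and cones, without taking retracts. Then $E\in SH^c$ is finite if and only if $ME$ is finite.
\item If $e=1$, then the motivic measure $K_0(\mathrm{Var}_k)\to K_0(SH^c)$ of \cite{ron} has the same kernel as the Gillet--Soul\'e measure.
\end{enumerate}
\end{coro}
\begin{proof}
Assertion 1 follows from Theorem \ref{tmain} and Proposition \ref{pmot}(\ref{imd}), and it implies assertion 3. By Thomason's theorem \cite{tho}, a compact object is finite if and only if its class lies in the subgroup of $K_0$ generated by the classes $[X\{n\}]$. The isomorphism $K_0(M^c)$ matches these two subgroups, which gives assertion 2.
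\end{proof}

\begin{rema}\label{rmain}
1. The map $K_1(M^c)$ need not be injective. For $k=\mathbb{R}$ the automorphism $\langle-1\rangle$ of $\pt$ becomes the identity in $DM$. Its class in $K_1(SH^c)$ is non-zero, since real realization sends it to $-1\in K_1(\sph)=\{\pm1\}$.

2. We have not determined whether the classes $[S_P]-1$ can be non-zero. Also, the surjectivity of $K_0(M^c)$ is a statement about classes. We do not claim that each Chow motive is itself the motive of a spectrum.

3. The proof of assertion I applies to any localizing invariant that commutes with filtered colimits and is truncating in the sense of \cite{lt}. Such an invariant inverts nilpotent extensions by ibid., so it sends $M^c$ to an equivalence.
\end{rema}

\section{On higher $K$-groups, Euler characteristics, and other supplements}\label{ssuppl}

In \S\ref{shigh} we bound the primes that occur in the higher relative $K$-groups. In \S\ref{seuler} we construct quadratic Euler characteristics of Chow motives. In \S\ref{sbase} we extend the main theorem to base schemes of characteristic $0$.

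\subsection{On higher $K$-groups}\label{shigh}

In this subsection $k$ is non-orderable and $(R,\lam)=(\sph,\z)$.

\begin{lem}\label{lunit}
Let $\ell\ne e$ be an odd prime, and let $E\in SH$ be connective and $\ell$-local. Then the fibre of $E\to UME$ is $(\ell-2)$-connective.
\end{lem}
\begin{proof}
We localize everything at $\ell$. The resulting category is generated by dualizable objects, so $UME\simeq H\z\otimes E$. Since the tensor product preserves connective objects, it suffices to treat the unit map $\pt\to H\z$.

By the Hopkins--Morel--Hoyois theorem \cite[Theorem 7.12]{hoy} we have $H\z=\mgl/(a_1,a_2,\dots)$, where $a_i:\pt\{i\}[i]\to\mgl$ are polynomial generators of the Lazard ring. Put $D=\mgl/(a_1,\dots,a_{\ell-2})$. As $\mgl$ is connective, so is $D$, and the fibre of $D\to H\z$ is $(\ell-1)$-connective.

The motive of $\mgl$ is the polynomial algebra on classes $b_i$, $i\ge1$, where $b_i$ stands for a summand $\pt\{i\}[i]$. The element $a_i$ acts through its classical Hurewicz image (see \cite[\S6]{hoy}). For $i\le\ell-2$ the number $i+1$ is not a power of $\ell$, so this image is a unit multiple of $b_i$ modulo decomposables. Hence $MD$ is the sum of the Tate motives indexed by the monomials in $b_{\ell-1},b_\ell,\dots$. So the cone $C$ of $\pt\to D$ is connective, and $MC$ is $(\ell-1)$-connective.

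Since $k$ is non-orderable, $\eta$ is killed by a power of $2$; so $\eta=0$ in our setting. Applying Proposition \ref{pmot}(\ref{imh}) repeatedly, we see that $C$ is $(\ell-1)$-connective. Thus the fibres of $\pt\to D$ and of $D\to H\z$ are both $(\ell-2)$-connective.
\end{proof}

\begin{theo}\label{thigh}
Let $k$ be non-orderable. Then the homotopy groups of $\Phi(M^c)$ are torsion, and $\Phi(M^c)_{(\ell)}$ is $(\ell-1)$-connective for every prime $\ell\ne e$.

Consequently, for $i\ge0$ the map $K_i(SH^c(k))\to K_i(DM^c(k))$ becomes bijective after inverting $e\cdot(i+1)!$.
\end{theo}
\begin{proof}
For $\ell=2$ the connectivity statement is part of Theorem \ref{tmain}. For the rest, as in the proof of that theorem, we may assume that $k$ is small, and it suffices to prove the same statements for each $\Phi(\phi_X)$.

Let $\ell\ne e$ be odd, and put $E=(LX)_{(\ell)}$. This object is connective and local. By Lemma \ref{lunit}, $\pi_i(E)\to\pi_i(UME)$ is an epimorphism for $i\le\ell-2$. Hence $\pi_i(ME)_{-j}(F)=0$ for all $i\le\ell-2$ and all test pairs. By Proposition \ref{pconn}(\ref{ic2}) the fibre of $ME\to L'ME$ is $(\ell-1)$-connective. Moreover, $L'ME=(L'MX)_{(\ell)}$, since $M$ sends the kernel of $L$ into that of $L'$. So the composition
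$$(LX)_{(\ell)}\to UME\to U(L'MX)_{(\ell)}$$
has $(\ell-2)$-connective fibre. By Proposition \ref{pconn}(\ref{ic3}), the same is true for $(\phi_X)_{(\ell)}$.

As $\ell$ can be arbitrarily large, $\phi_X$ is a rational equivalence. It is a nilpotent extension by Theorem \ref{tnil}. By Proposition \ref{pk}(\ref{ikl}), the homotopy groups of $\Phi(\phi_X)$ are torsion and $\Phi(\phi_X)_{(\ell)}\simeq\Phi((\phi_X)_{(\ell)})_{(\ell)}$. The latter spectrum is $(\ell-1)$-connective by Proposition \ref{pk}(\ref{ikw}).

For the last statement, the kernel of $K_i(M^c)$ is a quotient of $\pi_i\Phi(M^c)$, and the cokernel embeds in $\pi_{i-1}\Phi(M^c)$. These groups have no $\ell$-torsion if $\ell>i+1$ and $\ell\ne e$.
\end{proof}

\subsection{The quadratic Euler characteristic of a Chow motive}\label{seuler}

Now let $k$ be any perfect field of characteristic $\ne2$. If $e$ is invertible in $\pi_0R$, then every $E\in SH_R^c$ is dualizable. So it has an Euler characteristic $\chi(E)$, the trace of its identity. This is an element of the endomorphism ring of the unit, which equals $GW(k)\otimes\pi_0R$ by connectivity. By the additivity of traces \cite{may} we get a ring homomorphism
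$$\chi:K_0(SH^c_R)\to GW(k)\otimes\pi_0R,$$
which is natural in $R$.

Put $\widehat{GW}(k)=\varprojlim_m GW(k)/2^m$. The map $GW(k)[1/e]\to\widehat{GW}(k)$ is injective. Indeed, $GW(k)=\z\oplus I(k)$. If $e=1$ then $\bigcap_m2^mI(k)\subset\bigcap_mI^m(k)=0$, and if $e>1$ then $I(k)$ is killed by a power of $2$.

\begin{theo}\label{teuler}
1. There is a canonical ring homomorphism
$$\hat\chi:K_0(\chow(k,\ft))\cong K_0(DM^c_{\ft})\to\widehat{GW}(k)$$
such that $\hat\chi(ME\otimes\ft)=\chi(E)$ for all $E\in SH^c_{\sph[1/e]}$. Hence $\chi(E)$ depends only on the class of the motive of $E$ modulo $2$.

2. There is a unique ring homomorphism $K_0(\chow(k,\z[1/e]))\to GW(k)[1/e]$ that sends $[ME]$ to $\chi(E)$ for all such $E$.
\end{theo}
\begin{proof}
1. We apply Theorem \ref{tmain}(I) to $(R,\lam)=(\z/2^m,\ft)$; this case requires no assumption on $k$. We obtain homomorphisms
$$K_0(DM^c_{\ft})\stackrel{\cong}{\longleftarrow}K_0(SH^c_{\z/2^m})\stackrel{\chi}{\longrightarrow}GW(k)/2^m.$$
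They are compatible as $m$ varies, and we let $\hat\chi$ be their limit. The functor $E\mapsto ME\otimes\ft$ factors through $SH^c_{\z/2^m}$ for every $m$, which gives the formula.

2. The map $K_0(SH^c_{\sph[1/e]})\to K_0(\chow(k,\z[1/e]))$ is surjective by Theorem \ref{tmain}; recall that $e=1$ if $k$ is formally real. By assertion 1, $\chi$ vanishes on its kernel.
\end{proof}

\begin{coro}
Let $X$ and $Y$ be smooth projective varieties over $k$ whose motives have the same class in $K_0(\chow(k,\ft))$; for example, they may be isomorphic modulo $2$. Then $\chi(X)=\chi(Y)$ in $GW(k)$. If $X$ and $Y$ have pure dimension $2n$, then the intersection forms on $H^n(X,\Omega^n_X)$ and $H^n(Y,\Omega^n_Y)$ are Witt equivalent.
\end{coro}
\begin{proof}
The first part is contained in Theorem \ref{teuler}(1), since $GW(k)$ embeds in $GW(k)[1/e]$. By \cite[Corollary 8.7]{lr}, $\chi(X)$ is the class of the intersection form on $H^n(X,\Omega^n_X)$ plus a multiple of the hyperbolic plane.
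\end{proof}

\begin{rema}
The isomorphism of motives is not assumed to respect Poincar\'e duality. Moreover, a direct summand of the motive of $X$ modulo $2$ need not be self-dual, and need not come with a realization in $k$-vector spaces. Theorem \ref{teuler} nevertheless attaches to it an element of $\widehat{GW}(k)$, additively and multiplicatively.
\end{rema}

\subsection{On motives over a base}\label{sbase}

Let $S$ be a noetherian $\q$-scheme of finite dimension. Let $DM(S)$ be the category of modules in $SH(S)$ over the pullback of $H\z$ from $\spe\q$. If $S$ is the spectrum of a field, this is the category used above \cite{ro}.

\begin{theo}\label{tbase}
The map $K_i(SH^c(S))\to K_i(DM^c(S))$ is bijective for $i<0$. For $i=0$ it is surjective, with $2$-primary torsion kernel.

Suppose that each residue field $F$ of $S$ is non-orderable or satisfies $\cdim_2F(\sqrt{-1})\le2$; for example, $S$ may be a complex variety. Then the map is bijective for $i=0$ and surjective for $i=1$.
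\end{theo}
\begin{proof}
Write $\Phi(S)$ for the fibre of the map of $K$-theory spectra. Both $SH(-)$ and $DM(-)$ have the localization property and are continuous on compact objects; see \cite[\S\S2.3, 4.3, 7.2]{cd} and \cite{cdint}.

Let $j:V\to S$ be an open immersion with reduced closed complement $i:Z\to S$. For either theory, $j_\sharp$ is fully faithful and preserves compact objects, and $i^*$ identifies the quotient of the category of compact objects over $S$ by the image of $j_\sharp$ with the category of compact objects over $Z$. Since $j^*j_\sharp$ is the identity, $(j^*,i^*)$ is an equivalence on $K$-theory. These pullbacks commute with $M$, so $\Phi(S)\simeq\Phi(V)\times\Phi(Z)$. In particular, we may assume that $S$ is reduced.

Let $x\in\pi_n\Phi(S)$ be a class that vanishes at every point of $S$. By continuity it vanishes on a neighbourhood $V$ of a generic point. By noetherian induction it vanishes on the complement of $V$. Hence $x=0$. The same argument shows that a class that is $2$-primary torsion at every point is $2$-primary torsion. It remains to apply Theorem \ref{tmain} to the residue fields of $S$.
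\end{proof}

\end{document}
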